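# Almost-Quadratic Time-Space Tradeoffs for Graph Search

Claude

*Autonomous unpublished manuscript*

**Abstract.** The *time-space product* of an algorithm with read-only input and write-only output is its running time $T$ multiplied by the number $S$ of bits in its working memory. Linear-time graph search achieves a product of $mn^{1+o(1)}$ on graphs with $n$ vertices and $m\ge n$ edges. We prove that no algorithm does substantially better. Every randomized algorithm that outputs a path between two given vertices of a directed acyclic graph satisfies
$$TS\ge mn/2^{O(\sqrt{\log n\log\log n})}.$$
The same bound holds for listing half of the vertices reachable from a given vertex, topological sorting, strongly connected components, shortest-path trees in undirected graphs and bipartite perfect matching. The output may come in any order, and the model is that of unrestricted branching programs. In particular, in graphs of bounded degree, almost linear time requires $n^{1-o(1)}$ bits, and $n^{o(1)}$ bits require time $n^{2-o(1)}$.

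The proof rests on a random directed graph of size $K^{1+o(1)}$ that stores $K$ bits as reachability relations. Any $K^{1-o(1)}$ adaptive probes to the graph can be simulated exactly by reading $O(k)$ of the bits, except with probability $2^{-k}$.

## 1 Introduction

The *working memory* of an algorithm is the memory that it uses in addition to a read-only input and a write-only output. We measure it in bits and take all logarithms to base 2. The textbook searches of a graph with $n$ vertices and $m$ edges use $O(n+m)$ time and $O(n\log n)$ bits, and research on space-efficient graph algorithms has brought the space down to $O(n)$ bits [3, 14]. Hagerup and Kammer [15] used their choice dictionaries and related data structures to compute, in linear time, a spanning forest with $(1+\epsilon)n$ bits and a shortest-path spanning forest with $n\log 3+o(n)$ bits.

Far below $n$ bits, all known methods for directed graphs are slow. Savitch's algorithm [19] needs only $O((\log n)^2)$ bits, but superpolynomial time, and the best known space bound for polynomial time is $n/2^{\Omega(\sqrt{\log n})}$ [5]. This raises the question of whether a fast search really needs about one bit per vertex. Up to a factor of $n^{o(1)}$, we show that it does, for each of the following tasks.

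**Definition 1.1.** The *basic problems* are the following. Output items may be produced in any order and may be repeated.

- (a) Given a directed acyclic graph and vertices $s$ and $t$ such that $t$ is reachable from $s$, output the vertices of a path from $s$ to $t$.
- (b) Given a directed acyclic graph and a vertex $s$, output at least half of the vertices reachable from $s$, and no other vertices.
- (c) Given a directed acyclic graph, output every vertex with its position in a topological order.
- (d) Given a directed graph, output every vertex with a label in $\{1,\ldots,n\}$ that identifies its strongly connected component.
- (e) Given an unweighted undirected graph and a vertex $s$, output the (parent, child) pairs of a shortest-path tree rooted at $s$ that spans the component of $s$. Alternatively, output each vertex of that component with its distance from $s$.
- (f) Given a bipartite graph that has a perfect matching, output the edges of one.

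Our model of computation is the general branching program [9]. The input is stored in cells of $O(\log n)$ bits. A deterministic algorithm with $S\ge\log n$ bits has at most $2^S$ states and starts in a fixed state. In each step it probes one cell, chosen as an arbitrary function of its state and the step number. Depending also on the contents of the cell, it outputs any number of items and then moves to a new state or stops.

A randomized algorithm is a probability distribution over deterministic ones, so random bits are stored for free. It must be correct with probability at least $2/3$ on every legal input, and its time $T$ is the maximum expected number of steps. The model includes the word RAM with word length $\Theta(\log n)$. The input may contain, in fields of fixed width, the adjacency matrix as well as sorted arrays of the inneighbors and outneighbors of every vertex. The arrays may come with degrees, starting positions and cross pointers between the two entries of each edge.

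**Theorem 6.3.** *For all sufficiently large $n$ and all $m$ with $n\le m\le n^2$, every randomized algorithm that solves one of the basic problems for graphs with at most $n$ vertices and at most $m$ edges, in time $T$ and with $S\ge\log n$ bits, satisfies*
$$TS\ge\frac{mn}{2^{O(\sqrt{\log n\log\log n})}}.$$
*This holds even for graphs of maximum degree $O(m/n)$.*

For problems (a)–(e), the textbook algorithms show that the theorem determines the minimum time-space product to within a factor of $n^{o(1)}$. It follows that the spanning-forest algorithms of [15] cannot be replaced by almost-linear-time algorithms with $n^{1-\epsilon}$ bits (Corollary 6.4). We are not aware of a published lower bound in this model, for any of the basic problems, that exceeds the size of the graph by a polynomial factor.

Lower bounds for directed connectivity have been studied extensively on the jumping automata of Cook and Rackoff [11] and their extensions [6, 13]. Edmonds, Poon and Achlioptas [13] proved $T=2^{\Omega((\log(n/S))^2)}$ for $S\le n^{1-\epsilon}$ on node-named automata. That bound is much larger than ours and applies to the decision problem, but the automata can neither inspect an arbitrary vertex nor follow an edge backwards.

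For unrestricted algorithms, quadratic tradeoffs are known for sorting [7, 9] and for algebraic problems [1]. The bound $TS=\Omega(n^2)$ of Klauck, Špalek and de Wolf [17] for Boolean matrix-vector products can be read as a bound for reachability. Their matrix, however, has about $n^2/S$ nonzero entries, so the resulting time bound is only linear in the size of the graph. Aryanfard et al. [2] recently proved polynomial bounds on the update time of dynamic connectivity with bounded working memory.

Theorem 6.3 has two limitations. First, because of the factor $n^{o(1)}$, it does not show that linear time requires $\Omega(n)$ bits. Second, it says nothing about deciding whether a path exists. A polynomially superlinear time bound for an explicit decision problem in polylogarithmic space is a long-standing open problem (see [21]). Since (b) reduces to $n$ connectivity tests, raising the exponent 2 in our bound for (b) on sparse graphs would solve that problem.

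The final step of our proof is the method of Borodin and Cook [9]. It requires that an algorithm that probes a little less than the whole input can hardly produce any correct output. This appears to conflict with the nature of reachability, since following edges from $s$ produces a reachable vertex with every probe. Our main technical result, Theorem 5.2, overcomes the difficulty. It replaces $K$ edges, each present or absent, by a shared random graph of size $K^{1+o(1)}$ that has the same effect on reachability. An algorithm that makes $K^{1-o(1)}$ probes to this graph learns about only a few of the $K$ edges.

Several ideas in the construction have precedents. Behnezhad, Roghani and Rubinstein [8] used recursion to hide edges from algorithms that make enough probes to discover cycles. A hierarchy of masking regions serves a similar purpose in the lower bound of Czumaj, Peng and Wang [12] for testing acyclicity. Graphs that hide information in their reachability relation underlie the streaming lower bounds of [4, 10], and encodings that resist a bounded number of probes occur in zero-knowledge proofs [16]. We also use butterfly routing in the style of Valiant [20], as well as the fact that trees carry no information about the labels in a balanced block model (see [18]). We use none of these results as a black box.

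## 2 A Simple Way to Hide an Edge

This section describes the construction informally. The proofs do not depend on it.

Suppose that we can build graphs from two kinds of optional edges, expensive ones that are hard to probe and cheap ones that are less so. Use cheap edges to realize a random bipartite graph of degree about $\Delta$ on $N+N$ vertices. Declare a third of the vertices *active*, and let expensive edges block all passage through the other vertices. Of the edges between two active vertices, keep only about one in $\Delta$. The survivors are the only edges that can carry a path.

One can find a survivor by trying the neighbors of an active vertex, at a cost of about $\Delta$ expensive probes. Cheap probes hardly help. If active and inactive vertices have the same expected degree, a tree of cheap edges says nothing about which of its vertices are active. Only cycles are informative, and $r$ cheap probes close about $r^2/N$ cycles, ignoring powers of $\Delta$. Thus $g$ expensive and $r$ cheap probes expose about $g/\Delta+r^2/N$ survivors.

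A survivor is therefore a new kind of optional edge, $\Delta$ times more expensive than before, and we can iterate. If only a fraction $\varphi$ of the survivors is to be exposed, we can afford to expose a fraction of about $\Delta\varphi$ of the expensive edges and about $\sqrt\varphi$ of the cheap edges. The recursion on the expensive edges is long, but their number does not grow with $\Delta$. The recursion on the cheap edges increases the size by a power of $\Delta$ in each step, but it is short.

## 3 Preliminaries

For a binomial random variable $Z$ with mean $\mu$ we use the Chernoff bounds $\Pr(Z\le(1-\delta)\mu)\le e^{-\delta^2\mu/2}$, for $0\le\delta\le1$, and $\Pr(Z\ge2\mu)\le e^{-\mu/3}$. We also need a bound for adaptive trials.

**Lemma 3.1.** *Suppose that a random process carries out at most $z$ trials, each of which succeeds with probability at most $p$ when conditioned on everything that precedes it. For every $k\ge0$, the probability of more than $6zp+k$ successes is at most $2^{-k}$.*

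*Proof.* Let $j$ be the smallest integer larger than $6zp+k$. Any $j$ specified trials take place and succeed with probability at most $p^j$. A union bound gives $(ezp/j)^j\le2^{-j}$. ∎

A *network* is a directed graph $\Gamma$ without loops or parallel edges, each of whose edges is either *fixed* or a *switch*. A *setting* $\sigma$ turns each switch on or off, and $\Gamma[\sigma]$ is the graph formed by the fixed edges and the switches that are on. The network itself may contain cycles.

**Definition 3.2.** An *encoding of $K$ bits* consists of a network $\Gamma$ without isolated vertices and, for each $x\in\{0,1\}^K$, a probability distribution $E(x)$ over its settings. The network has distinct vertices $\mathrm{in}_1,\ldots,\mathrm{in}_K$ without entering edges and $\mathrm{out}_1,\ldots,\mathrm{out}_K$ without leaving edges. The *size* of the encoding is the number of edges of $\Gamma$.

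The encoding has *depth* $\ell$ and *error* $\epsilon$ if, for every $x$, a setting $\sigma$ drawn from $E(x)$ is *good* with probability at least $1-\epsilon$. This means that no walk in $\Gamma[\sigma]$ has more than $\ell$ edges, and that $\mathrm{out}_j$ is reachable from $\mathrm{in}_i$ in $\Gamma[\sigma]$ exactly if $i=j$ and $x_i=1$.

A *strategy* is a possibly randomized rule that probes switches one at a time, choosing each probe in the light of the earlier answers.

**Definition 3.3.** A *simulator* for an encoding is a randomized procedure that may read bits of $x$ and answers probes one at a time. For every $x$ and every strategy, the probes and answers must have the same distribution as when the answers come from a setting drawn from $E(x)$.

The encoding is *$(h,q,\eta)$-hiding* if it has a simulator that, for every $x$ and every strategy with at most $h$ probes, reads more than $q$ bits with probability at most $\eta$.

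Let $A$ be a set of switches in a network $\Gamma$, and let $E'$ be an encoding whose bits are indexed by $A$. To *substitute* $E'$ for $A$, add a disjoint copy of the network of $E'$ and replace each switch $e=(u,v)$ in $A$ by the fixed edges $(u,\mathrm{in}_e)$ and $(\mathrm{out}_e,v)$. Given a setting $\sigma$ of $\Gamma$, draw the setting of the new switches from $E'(\sigma|_A)$. When we substitute for two disjoint sets, the two draws are independent given $\sigma$.

**Lemma 3.4.** *Substitute encodings of depth $\ell'$ for one or two disjoint sets of switches of $\Gamma$, and suppose that their settings are good. The walks between vertices of $\Gamma$ in the resulting graph, with the new vertices omitted, are exactly the walks in $\Gamma[\sigma]$. If no walk in $\Gamma[\sigma]$ has more than $\ell$ edges, no walk in the resulting graph has more than $(\ell+2)(\ell'+2)$ edges.*

*Proof.* A walk that enters a substituted network at $\mathrm{in}_e$ can leave it only at $\mathrm{out}_e$, and it can do so exactly if $e$ is on in $\sigma$. Such an excursion has at most $\ell'+2$ edges. An arbitrary walk may in addition have an incomplete excursion at each end. ∎

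**Lemma 3.5.** *Let the switches of an encoding $E$ be partitioned into $A_1$ and $A_2$, where $A_2$ may be empty. Suppose that $E$ has a simulator that reads more than $q$ bits with probability at most $\eta$ whenever at most $q_j$ probes go to $A_j$, for $j=1,2$. Substituting an $(h,q_j,\eta_j)$-hiding encoding $E_j$ for $A_j$, for $j=1,2$, yields an $(h,q,\eta+\eta_1+\eta_2)$-hiding encoding.*

*Proof.* Answer probes with the simulators of $E_1$ and $E_2$, and pass each bit that they wish to read as a probe to the simulator of $E$. Together with the given strategy, the first two simulators form a strategy against $E$. They therefore behave as if a setting $\sigma$ had been drawn from $E(x)$ in advance.

Condition on $\sigma$. To the simulator of $E_j$, the rest of the system is a strategy. We can thus replace the two simulators by actual settings, one after the other, which shows that the answers have the correct distribution. If at most $h$ probes are made, the simulator of $E_j$ reads more than $q_j$ bits with probability at most $\eta_j$. Stopping the combined strategy just before it exceeds $q_1$ or $q_2$ changes the run with probability at most $\eta_1+\eta_2$, and the assumption on $E$ applies to the stopped strategy. ∎

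## 4 An Encoding with Two Kinds of Switches

In this section we prove the following lemma, in which $C=10^7$. Its *guards* and *routers* are the expensive and cheap edges of Section 2.

**Lemma 4.1.** *Let $\beta$, $\Delta$ and $K$ be integers with $8\le\beta\le\Delta\le K$, and let $N=2^\nu$ be the smallest power of 2 with $N\ge\beta K$. There is an encoding of $K$ bits with depth $2\nu+7$ and error $(\nu+3)Ne^{-\beta/144}$ whose edges are $5N$ switches called guards, $24\nu N\Delta^2$ switches called routers, and $12N\Delta$ fixed edges.*

*The encoding has a simulator with the following property. For all $1\le k\le g\le r$, every $x$ and every strategy that probes at most $g$ guards and at most $r$ routers, the simulator reads more than*
$$C\left(\frac g\Delta+\frac{\Delta^2r^2}{K}+k\right)$$
*bits with probability at most $3\cdot2^{-k}$.*

### 4.1 The Construction

Let $U$ and $V$ be disjoint copies of $\{0,1\}^\nu$, whose elements we call *left* and *right* vertices. Partition $U$ into $K$ *bundles* of at least $\beta$ vertices each. Given $x$, carry out the following experiment, with independent random choices throughout.

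1. Form a bipartite graph $B$ by including each pair in $U\times V$ with probability $\Delta/N$.
2. Make each vertex in $U\cup V$ *active* with probability $1/3$.
3. For each $v\in V$, draw a *pointer* $\pi(v)$ uniformly from $\{1,\ldots,D_v\}$, where $D_v=\max\{\Delta,\deg_B(v)\}$. If $\pi(v)\le\deg_B(v)$, call the $\pi(v)$th edge at $v$, in the order of the left endpoints, *special*.
4. *Mark* each special edge with probability $1/3$. Mark every other edge of $B$ with probability $1/4$, $1/2$ or $0$ if it has 0, 1 or 2 active endpoints, respectively.
5. Give each $u\in U$ a uniformly random *sign* $\rho(u)\in\{0,1\}$. If $v\in V$ has a special edge $(u,v)$ and $u$ lies in bundle $j$, set $\rho(v)=\rho(u)\oplus x_j$. If $v$ has no special edge, give it a uniformly random sign.

We need two properties of step 4. The first holds because $\frac13\cdot0+\frac23\cdot\frac12=\frac13\cdot\frac12+\frac23\cdot\frac14=\frac13$.

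- **(P1)** Fix whether an edge is special and the activity of one of its endpoints. Averaged over the activity of the other endpoint, the edge is marked with probability $1/3$.
- **(P2)** An edge with an inactive endpoint is marked with probability between $1/4$ and $1/2$.

A *wire* is a marked edge with two active endpoints. Every wire is special, so a right vertex has at most one wire.

We realize the marked edges in a *routing network*. Its *nodes* are the pairs $(i,\omega)$ with $0\le i\le\nu$ and $\omega\in\{0,1\}^\nu$. The *route* of $(u,v)\in U\times V$ consists of the nodes whose string $\omega$ has the first $i$ bits of $v$ followed by the last $\nu-i$ bits of $u$, for $i=0,\ldots,\nu$. The $N$ pairs whose routes contain a given node form its *rectangle*. In particular, the rectangle of $(\nu,v)$ is $U\times\{v\}$.

Each node consists of $2\Delta$ vertices called *slots*. For $i=1,\ldots,\nu$, a router leads from every slot of $(i-1,\omega)$ to every slot of the two nodes $(i,\omega')$ for which $\omega'$ agrees with $\omega$ outside position $i$. Each $u\in U$ has a *terminal* with fixed edges to all slots of $(0,u)$, and each $v\in V$ has a terminal with fixed edges from all slots of $(\nu,v)$.

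The edges of $B$ in the rectangle of a node are assigned to distinct slots of the node, in lexicographic order and as long as slots remain. A router is on exactly if its two slots are assigned the same edge and that edge is marked. If no rectangle contains more than $2\Delta$ edges of $B$, the terminal of $u$ reaches that of $v$ exactly if $(u,v)$ is a marked edge.

The network of the encoding contains three identically set copies of the routing network, indexed by $0$, $1$ and $*$. In copy $*$ all edges are reversed. Write $w_0$, $w_1$ and $w_*$ for the three terminals of $w\in U\cup V$. For each $u$ in bundle $j$, each $v\in V$ and each $b\in\{0,1\}$ there are the following guards:

- $(\mathrm{in}_j,u_b)$, which is on exactly if $u$ is active and $\rho(u)=b$;
- $(v_b,v_*)$, which is on exactly if $v$ is active and $\rho(v)\ne b$;
- $(u_*,\mathrm{out}_j)$, which is on exactly if $u$ is active.

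We call these the guards *at* $u$ and *at* $v$. The edge counts are as stated in Lemma 4.1, and no walk has more than $2\nu+7$ edges.

**Proposition 4.2.** *The encoding has error $(\nu+3)Ne^{-\beta/144}$.*

*Proof.* Suppose that no rectangle contains more than $2\Delta$ edges and that every bundle contains an endpoint of a wire. A path from $\mathrm{in}_i$ to $\mathrm{out}_j$ passes through terminals $u_b$, $v_b$, $v_*$ and $u'_*$, where $(u,v)$ and $(u',v)$ are wires. Hence $u=u'$ and $i=j$. Moreover $\rho(u)=b\ne\rho(v)$, so $x_j=1$. Conversely, if $x_j=1$, every wire from bundle $j$ yields such a path. Thus the setting is good.

Some rectangle contains more than $2\Delta$ edges with probability at most $(\nu+1)Ne^{-\Delta/3}$. A given bundle has fewer than $\beta/4$ active vertices with probability at most $e^{-\beta/96}$. Fix the activities in $U$ so that it has at least $\beta/4$.

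A right vertex has degree at least $\Delta/2$ with probability at least $1/2$, and therefore has a special edge with probability at least $1/4$. By symmetry, the left endpoint of that edge is uniformly distributed. Each right vertex thus independently has a wire to the bundle with probability at least
$$\frac14\cdot\frac{\beta}{4N}\cdot\frac13\cdot\frac13=\frac{\beta}{144N}.$$
The bundle has no wire with probability at most $e^{-\beta/144}$. A union bound over the $K\le N$ bundles completes the proof. ∎

### 4.2 The Simulator

The simulator carries out steps 1–4 in advance and generates signs when they are needed to answer a probe to a guard. For each $u$ in bundle $j$ it keeps two initially undefined values, $\rho(u)$ and $\rho(u)\oplus x_j$. The one that is needed first is chosen uniformly at random. If the other is needed as well, the simulator reads $x_j$. The pair has the correct distribution in either order, so the simulation is exact, even jointly with the outcomes of steps 1–4.

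We can therefore carry out the analysis in the original experiment. Fix $x$ and a strategy, which we may assume to be deterministic. We translate its probes into *inspections*. Inspecting an edge of $B$ reveals whether it is marked, and inspecting a vertex reveals its activity and its sign.

- A probe to a router whose two slots are assigned the same edge inspects that edge.
- A probe to a guard at $u\in U$ inspects $u$.
- A probe to a guard at $v\in V$ inspects first all edges of $B$ at $v$, one by one, and then $v$.

Nothing is inspected twice. Given $B$, the results of the inspections determine the answers to the probes. Let $F$ and $I$ be the sets of edges and vertices inspected so far, so that $|I|\le g$. The number of bits read by the simulator is at most the final number of special edges with both endpoints in $I$.

Let $X$ be the final *cycle rank* of the graph $(U\cup V,F)$, i.e., the minimum number of edges whose removal leaves a forest.

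**Proposition 4.3.** *Except with probability $2\cdot2^{-k}$, we have $X\le X_0$, where $X_0=3750\Delta^3r^2/N+k$.*

*Proof.* Steps 2–5 can be driven by random values that are independent of $B$. These are the activities, a uniform bit for each vertex, and a uniform real number in $(0,1]$ for each $v\in V$ and each pair in $U\times V$. The number of $v$, multiplied by $D_v$ and rounded up, gives $\pi(v)$. The number of a pair is compared with its marking probability. Fix all these values.

A probe to a router is now resolved by exposing $B$ on at most three rectangles. These are the rectangles of its two nodes and, if it inspects an edge $(u,v)$, the rectangle $U\times\{v\}$. A probe to a guard needs at most one rectangle. Expose the pairs one at a time, none of them twice. At most $4rN$ pairs are exposed, each is an edge with conditional probability $\Delta/N$, and all edges in $F$ are found in this way. By Lemma 3.1, at most $24r\Delta+k\le f$ edges are found, where $f=25r\Delta$, except with probability $2^{-k}$.

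Call a pair *risky* if, when it is exposed, both of its endpoints are incident with edges found earlier. The last edge found on any cycle is risky, so $X$ is at most the number of risky edges. If at most $f$ edges are found, at most $f^2$ pairs are risky. By Lemma 3.1, the first $f^2$ risky pairs include at most $6f^2\Delta/N+k=X_0$ edges, except with probability $2^{-k}$. ∎

### 4.3 The Number of Exposed Special Edges

The following proposition is the central step of the analysis. In its proof we give away some extra information, chosen so that every vertex of unknown activity lies on at most two informative edges.

**Proposition 4.4.** *For every fixed $B$, the probability that $X\le X_0$ and that more than $1740(g+X_0)/\Delta+k$ special edges have both endpoints in $I$ is at most $2^{-k}$.*

*Proof.* The *core* is the largest subgraph of $(U\cup V,F)$ in which every vertex outside $I$ has degree at least 2. It is obtained by repeatedly deleting vertices outside $I$ of degree at most 1. It contains $I$ and is an induced subgraph of $(U\cup V,F)$.

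A *joint* is a vertex that belongs to $I$ or has degree at least 3 in the core. An edge is *tested* if it lies in the core and its right endpoint is a joint. The core, the set of joints and the set of tested edges only grow with $F$ and $I$. Every special edge with both endpoints in $I$ belongs to $F$ and hence is tested.

We first count the tested edges. Let $\delta(w)$ be the degree of $w$ in the final core. Summed over the core, $\delta(w)-2$ gives twice the difference between the numbers of edges and vertices, which is at most $2X$. Vertices of the core that are not joints contribute 0. For a joint $w$ we have $\delta(w)\le3(\delta(w)-2)$ if $w\notin I$, and $\delta(w)\le3(\delta(w)-2)+6$ in any case. The degrees of the joints therefore sum to at most $6X+6|I|$. If $X\le X_0$, the number of tested edges is at most
$$\tau=6(X_0+g).$$

Imagine an observer who knows $B$ and follows the inspections. The core that will result from an inspection is known before its result. At each inspection, the observer receives the following information, in this order:

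1. for each edge that becomes tested, one at a time, whether it is special (we call this a *test*, and call it *positive* if the edge is special);
2. the activity of each vertex that becomes a joint;
3. the result of the inspection.

We claim that a test of an edge at $v\in V$, preceded by $j$ other tests at $v$, is positive with probability at most
$$\frac{24}{D_v-j}\tag{1}$$
when conditioned on the observer's history.

Consider the moment just before the test, and let $F$, $I$, the core and the joints be those from before the current inspection. The history consists of the marks of $F$, the activities of the joints, the signs of $I$ and the outcomes of the earlier tests. The next variable to be revealed is always determined by the preceding history. Conditioning on the history therefore just means conditioning on these variables having their observed values.

*The signs can be ignored.* Group the vertices of $I$ according to the uniform bit of step 5 from which their signs are derived. A group with at least two members consists of a left vertex $u$, if $u\in I$, and of the vertices in $I\cap V$ whose special edges end at $u$. These special edges belong to $F$. Since $u$ is in $I$ or is incident with two of them, they lie in the core and have been tested.

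The tests thus determine the groups, as well as the differences between the signs within each group. Hence the observed signs have the same probability for all activities, pointers and marks that agree with the rest of the history.

*Only the core matters.* By Bayes' rule, the conditional probability of an assignment of activities and pointers that agrees with the revealed activities and tests is proportional to its prior probability times
$$\prod_{e\in F}\Pr(\text{the mark of $e$ is as observed}\mid\text{activities and pointers}).\tag{2}$$
Sum out the activities of the vertices outside the core, in the order in which these vertices are deleted. None of these activities has been revealed. When its turn comes, each of them occurs in at most one remaining factor. By (P1), the summation turns that factor into the constant $1/3$ or $2/3$, whatever the pointers are. For the joint distribution of all pointers and of the activities in the core, we may therefore restrict the product (2) to the edges of the core.

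*The pointer of $v$.* If an earlier test at $v$ was positive, the claim is trivial. Otherwise $D_v-j$ values of $\pi(v)$ remain. Condition further on all other pointers and on the activities of all vertices of the core other than $v$. Only the factors of the core edges at $v$ can still vary.

If $v$ is a joint, all these edges have been tested and are not special, so the remaining values of $\pi(v)$ are equally likely. If $v$ is not a joint, its activity has not been revealed and there are at most two such edges. By (P2), averaging the product of their factors over the activity of $v$ gives every remaining value of $\pi(v)$ a weight between $\frac23\cdot(\frac14)^2=\frac1{24}$ and $1$. This proves (1).

Call a test *early* if it is preceded by fewer than $\Delta/2$ tests at the same right vertex, and *late* otherwise. By (1), an early test is positive with conditional probability at most $48/\Delta$. By Lemma 3.1, at most $288\tau/\Delta+k$ of the first $\tau$ early tests are positive, except with probability $2^{-k}$.

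If there are at most $\tau$ tests in all, at most $2\tau/\Delta$ vertices have late tests, and each of them has at most one positive test. The number of positive tests is then at most $290\tau/\Delta+k=1740(g+X_0)/\Delta+k$. ∎

By Propositions 4.3 and 4.4, except with probability $3\cdot2^{-k}$ the simulator reads at most
$$\frac{1740}{\Delta}\left(g+\frac{3750\Delta^3r^2}{N}+k\right)+k\le C\left(\frac g\Delta+\frac{\Delta^2r^2}{K}+k\right)$$
bits. This ends the proof of Lemma 4.1.

## 5 Encodings That Withstand Many Probes

We now substitute recursively constructed encodings for the guards and for the routers.

**Lemma 5.1.** *Let $W$ be sufficiently large and take $\beta=\lceil\log W\rceil^2$. Let $1\le k\le h$ and define $q_i=h/\beta^{i^2}+2Ck$. For all integers $i\ge0$ and $K$ with*
$$\beta^{6i}h\le K\le W/\beta^{28i}$$
*there is an encoding of $K$ bits with size at most $\beta^{28i}K$, depth $\beta^{28i}$ and error $(2^i-1)/W$ that is $(h,q_i,3(2^i-1)2^{-k})$-hiding. The encoding does not depend on $h$ or $k$.*

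*Proof.* We use induction on $i$. For $i=0$, take a single switch $(\mathrm{in}_j,\mathrm{out}_j)$ for each bit.

For $i\ge1$, start with the encoding of Lemma 4.1 for $\Delta=\beta^{2i}$. Since $N<2\beta K\le W$, we have $\nu\le\sqrt\beta$, and the error is at most $1/W$. The numbers $K_1$ of guards and $K_2$ of routers satisfy
$$K\le K_1\le\beta^2K,\qquad K\le K_2\le\beta^{4i+2}K\le\beta^{6i}K.$$
Let $i'=\lfloor3i/4\rfloor\le i-1$. Substitute the encoding with index $i-1$ for the guards and the encoding with index $i'$ for the routers. Both exist by induction, because
$$\beta^{28(i-1)}K_1\le\beta^{28i-26}K\le W\qquad\text{and}\qquad\beta^{28i'}K_2\le\beta^{27i}K\le W.$$

The resulting size is at most
$$12N\Delta+2K_1+2K_2+\beta^{28(i-1)}K_1+\beta^{28i'}K_2\le7\beta^{28i-1}K\le\beta^{28i}K.$$
By Lemma 3.4, the depth is at most $(2\nu+9)(\beta^{28(i-1)}+2)\le\beta^{28i}$, and the error is at most $(1+2(2^{i-1}-1))/W=(2^i-1)/W$.

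Take $g=q_{i-1}$ and $r=q_{i'}$, so that $k\le g\le r$. From $i'\ge3(i-1)/4$ we get $2(i')^2\ge(i-1)^2$, and hence
$$r^2\le\frac{2h^2}{\beta^{(i-1)^2}}+2(2Ck)^2\le4Chg.$$
Since $K\ge\Delta^3h$, this gives $\Delta^2r^2/K\le4Cg/\Delta$. Moreover $g/\Delta\le q_i/\beta$, because $(i-1)^2+2i=i^2+1$. For large $W$, the bound of Lemma 4.1 is therefore at most
$$\frac{C(4C+1)q_i}{\beta}+Ck\le q_i.$$
By Lemma 3.5, it is exceeded with probability at most $3(1+2(2^{i-1}-1))2^{-k}=3(2^i-1)2^{-k}$. ∎

**Theorem 5.2.** *There is a constant $c$ such that the following holds with $\lambda(K)=2^{c\sqrt{\log K\log\log K}}$. For every sufficiently large $K$ there is an encoding of $K$ bits with size at most $K\lambda(K)$, depth $\lambda(K)$ and error $1/K$ that is $(K/\lambda(K),ck,2^{-k})$-hiding for all $k$ with $\log K\le k\le K/\lambda(K)$.*

*Proof.* Apply Lemma 5.1 with
$$W=K^2,\qquad i=\left\lceil\sqrt{\log K/\log\beta}\right\rceil,\qquad h=2K/\beta^{28i}$$
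and with $2k$ in place of $k$. We have $\beta^{28i}=2^{O(\sqrt{\log K\log\log K})}$, so we can choose $c\ge5C$ such that $\beta^{28i}\le\lambda(K)\le K$ for large $K$. The conditions of the lemma are then satisfied. Since $\beta^{i^2}\ge K$, the simulator reads at most $1+4Ck\le ck$ bits, except with probability $3\cdot2^i\cdot2^{-2k}\le2^{-k}$. The error is at most $2^i/K^2\le1/K$. ∎

The next encoding is used to make the lower bound grow with the density of the graph.

**Lemma 5.3.** *For all positive integers $K$ and $d$ there is an encoding of $K$ bits with at most $4K+2d$ vertices, maximum degree $2d$, depth 2 and error 0 that is $(h,6h/d+k,2^{-k})$-hiding for all $h,k\ge0$.*

*Proof.* Divide the indices into $\lceil K/d\rceil$ groups of at most $d$, and give each group $2d$ *middle* vertices. For each index $j$ and each middle vertex $w$ of its group, there are switches $(\mathrm{in}_j,w)$ and $(w,\mathrm{out}_j)$. Choose a uniformly random injection $\phi$ from each group to its middle vertices. The two switches of the pair $(j,w)$ are on exactly if $w=\phi(j)$ and $x_j=1$.

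The simulator draws $\phi$ and reads $x_j$ at the first probe to a switch of the pair $(j,\phi(j))$. Call such a probe a *hit*. Fix $x$ and a deterministic strategy, and let $z$ be the smallest integer larger than $6h/d+k$.

The positions of the first $z$ hits in the sequence of probes determine all answers up to the last of them, since any other probe concerns a pair already hit or is answered "off". The positions therefore prescribe the values of $\phi$ at $z$ distinct indices, and $\phi$ has these values with probability at most $d^{-z}$. A union bound over the positions gives $(eh/(zd))^z\le2^{-z}$. ∎

## 6 Applications to Graph Problems

Let $c$ and $\lambda$ be as in Theorem 5.2, let $n$ be sufficiently large, and take
$$\Lambda=\lambda(n),\qquad M=\lfloor n/\Lambda^4\rfloor,\qquad d=\lceil m/(n\Lambda^4)\rceil\le M+1.$$
Draw $y$ uniformly from $\{0,1\}^M$. We construct graphs in which every correct output discloses much of $y$. The construction does not depend on $S$.

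We start from one of two *host networks*. Both contain vertices $a_{i,b}$ for $1\le i\le M$ and $b\in\{0,1\}$.

The *chain* has further vertices $s=p_0,p_1,\ldots,p_M=t$ and fixed edges $(a_{i,b},p_i)$. Its switches are $(p_{i-1},a_{i,b})$, which is on exactly if $y_i=b$, and $(a_{i,b},s)$, which is on exactly if $y_i\ne b$. With this setting the chain is acyclic and has a unique path from $s$ to $t$. The path contains $a_{i,y_i}$ for every $i$. The other vertices $a_{i,b}$ reach $s$, but are not reachable from it.

The *star* has one further vertex $s$ and the switches $(s,a_{i,b})$, each of which is on exactly if $y_i=b$.

Let $K\in\{2M,4M\}$ be the number of switches of the host. We transform the host in four steps.

1. Substitute the encoding of Theorem 5.2 for its switches.
2. Give every vertex a balanced binary intree and outtree of fixed edges, and attach its entering and leaving edges to distinct leaves of these trees. All indegrees and outdegrees are now at most 2.
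3. Substitute the encoding of Lemma 5.3 for all switches. Call the resulting network $\Gamma$.
4. Add two *twins* $w^-$ and $w^+$ for every vertex $w$ of $\Gamma$. Replace a switch $(u,v)$ by the edges $(u,v)$ and $(u^-,v^+)$ if it is on, and by $(u,v^+)$ and $(u^-,v)$ if it is off.

The result is a directed graph $G$ with $O(\Lambda M)$ vertices and maximum degree $O(d)$. A twin is a source or a sink and cannot be an inner vertex of a walk.

Call the construction *successful* if the setting drawn in step 1 is good, which happens with probability at least $1-1/K$. By Lemma 3.4, $G$ is then acyclic, and its walks between host vertices, restricted to the host vertices, are exactly the walks of the host. In the case of the star, no walk in $G$ has more than $L$ edges, for a fixed $L=O(\Lambda\log n)$.

A *claim* is a statement of the form $y_i=b$. We say that it *concerns* the index $i$.

**Lemma 6.1.** *For each basic problem, an instance can be derived from $G$ with the following properties.*

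- *(i) It has at most $n$ vertices, at most $m$ edges and maximum degree $O(m/n)$. Every cell of its representation is determined by $O(\log n)$ switches of $\Gamma$.*
- *(ii) There is a fixed rule that translates each output item into at most one claim, with the aid of a parameter in $\{1,\ldots,n\}$. If the construction is successful, the instance is legal, and for every correct output there is a value of the parameter for which all claims are true and concern at least $M/3$ indices.*

*Proof.* We use the star for (e) and the chain for the other problems. Only (c) and (d) need the parameter.

(a) Use $G$. Every path from $s$ to $t$ contains $a_{i,b}$ exactly if $y_i=b$. The output of $a_{i,b}$ is translated into this claim.

(b) Let $n'$ be the number of vertices of $G$. Attach to each $a_{i,b}$ an outgoing path of $Q=\lceil3n'/M\rceil$ new vertices, and translate each of them into the claim $y_i=b$. Exactly $MQ$ new vertices are reachable from $s$. A correct output contains at least $(MQ-n')/2\ge MQ/3$ of them, and these come from at least $M/3$ paths.

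(c) Use $G$, and let the parameter be the position of $s$. The vertex $a_{i,b}$ comes after $s$ exactly if $y_i=b$.

(d) Add the edge $(t,s)$ to $G$, and let the parameter be the label of $s$. The vertex $a_{i,b}$ has this label exactly if $y_i=b$.

(e) Form an undirected graph with a vertex $(w,\ell)$ for each vertex $w$ of $G$ and each $\ell\in\{0,\ldots,L\}$. For $\ell<L$, join $(v,\ell)$ to $(w,\ell+1)$ if $v=w$ or $(v,w)$ is an edge of $G$. For each $i$, add a vertex $z_i$ adjacent to $(a_{i,0},L)$ and $(a_{i,1},L)$. Take $(s,0)$ as the root.

All edges join consecutive layers. Hence $(w,L)$ has distance $L$ from the root if $w$ is reachable from $s$ in $G$, and a larger distance otherwise. Thus $(a_{i,b},L)$ has distance $L$ exactly if $y_i=b$, and the parent of $z_i$ in every shortest-path tree is $(a_{i,y_i},L)$.

(f) Form a bipartite graph with a vertex $w'$ for each vertex $w\ne t$ of $G$ and a vertex $w''$ for each $w\ne s$. Include $\{v',w''\}$ for each edge $(v,w)$ of $G$ with $v\ne t$ and $w\ne s$, and include $\{w',w''\}$ for each $w\notin\{s,t\}$.

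A perfect matching corresponds to a path from $s$ to $t$ together with vertex-disjoint cycles, all remaining vertices being matched to their own copies. Since $G$ is acyclic, there are no cycles. A perfect matching therefore exists, and the edge that it contains at $a'_{i,b}$ is $\{a'_{i,b},a''_{i,b}\}$ exactly if $y_i\ne b$.

It remains to verify (i). Every instance has $O(\Lambda^2M\log n)=o(n)$ vertices and maximum degree $O(d)=O(m/n)$, and hence $o(m)$ edges. By step 4, the degrees do not depend on the setting of $\Gamma$. For (f), note that all edges at $s$ and $t$ are fixed.

Number $w$, $w^-$ and $w^+$ consecutively, separately within each layer in (e) and within each side in (f). Changing a switch then only exchanges a neighbor for its twin, or conversely, without changing its position in a sorted array. Every array entry, cross pointer and matrix entry thus depends on at most one switch, and a cell overlaps $O(\log n)$ such fields. ∎

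**Lemma 6.2.** *Let $h=\lfloor m/\Lambda^{10}\rfloor$ and $\log n\le k\le M/\Lambda$. Consider a deterministic procedure that probes at most $h$ cells of an instance of Lemma 6.1 and makes a set of claims. The probability that its claims are all true and concern at least $(c+1)k$ indices is at most $3\cdot2^{-k}$.*

*Proof.* The procedure can be run with
$$O(h\log n)\le\frac{m}{12\Lambda^9}\le\frac{dM}{6\Lambda}$$
probes to switches of $\Gamma$. By Lemma 5.3, these can be simulated with at most $M/\Lambda+k\le K/\lambda(K)$ probes to the switches introduced in step 1, except with probability $2^{-k}$. By Theorem 5.2 and Lemma 3.5, the procedure can therefore be simulated exactly while reading at most $ck$ switches of the host, except with probability $2\cdot2^{-k}$.

Each switch of the host is determined by one bit of $y$. Given the random choices of the simulation and the bits of $y$ that it reads, the other bits are independent and uniform. If at most $ck$ bits are read and the claims concern at least $(c+1)k$ indices, at least $k$ of these indices belong to unread bits. The corresponding claims are all true with probability at most $2^{-k}$. ∎

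**Theorem 6.3.** *For all sufficiently large $n$ and all $m$ with $n\le m\le n^2$, every randomized algorithm that solves one of the basic problems for graphs with at most $n$ vertices and at most $m$ edges, in time $T$ and with $S\ge\log n$ bits, satisfies*
$$TS\ge\frac{mn}{2^{O(\sqrt{\log n\log\log n})}}.$$
*This holds even for graphs of maximum degree $O(m/n)$.*

*Proof.* Let $k=\min\{4S,M/\Lambda\}$ and $\kappa=(c+1)k$, so that $\kappa\le M/3$. Take $J=\lfloor M/(3\kappa)\rfloor$ if $k=4S$, and $J=1$ otherwise. In both cases $J\ge1$ and $J\kappa\le M/3$. Also $JS\ge M/\Lambda^2$, because $J\ge M/(24(c+1)S)$ in the first case and $S\ge M/(4\Lambda)$ in the second.

Run the algorithm on the random instance of Lemma 6.1. Fix its random choices, and divide its first $Jh$ steps into $J$ *stages* of $h$ steps each, with $h$ as in Lemma 6.2. Suppose that the construction is successful and that the algorithm stops with a correct output within these stages. For some value of the parameter, some stage then makes claims that are all true and concern at least $\kappa$ indices.

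The number of a stage, its starting state and the parameter together define a procedure to which Lemma 6.2 applies. If $k=4S$, there are at most $J\cdot2^S\cdot n\le2^{3S}$ such procedures. Otherwise there is a single stage with a fixed starting state, and there are at most $n$ procedures. In both cases a union bound shows that the event under consideration has probability at most $3/n$. This remains true when we average over the random choices of the algorithm.

On the other hand, by Markov's inequality, on every legal instance the algorithm stops with a correct output within $3T$ steps with probability at least $1/3$. The construction is successful with probability at least $1-1/K$. Hence $3T>Jh$, and
$$TS\ge\frac{hM}{3\Lambda^2}\ge\frac{mn}{\Lambda^{17}}.\qquad∎$$

**Corollary 6.4.** *The bound of Theorem 6.3 holds for breadth-first and depth-first search from a given vertex of a directed graph. It also holds for the two tasks studied in [15] of computing a spanning forest of a directed graph and a shortest-path spanning forest of a directed or undirected graph, each consistent with a given vertex order.*

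*For every fixed $\epsilon>0$, an algorithm for one of these tasks or for a basic problem that uses $O(n^{1-\epsilon})$ bits needs time $mn^{\epsilon-o(1)}$.*

*Proof.* A search from $s$ that outputs the vertices that it visits solves problem (b). In the formulation of [15], each vertex of a forest is output with its parent and the index of its tree, and the first tree spans the vertices reachable from the first vertex in the given order. Put $s$ first and discard the items of all other trees. What remains solves (b) in the directed case, and it solves (e) in the case of a shortest-path forest of an undirected graph. The last statement follows by dividing the bound by $S$. ∎

## References

1. K. Abrahamson. Time-space tradeoffs for algebraic problems on general sequential machines. *J. Comput. Syst. Sci.* 43, 1991.
2. B. Aryanfard, M. Henzinger, J. Kuszmaul, J. Nogler, and V. Vassilevska Williams. Connectivity in a new bounded-space dynamic model. arXiv:2611.08351, 2026.
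3. T. Asano, T. Izumi, M. Kiyomi, M. Konagaya, H. Ono, Y. Otachi, P. Schweitzer, J. Tarui, and R. Uehara. Depth-first search using $O(n)$ bits. In *Proc. ISAAC*, 2014.
4. S. Assadi and J. Sundaresan. Hidden permutations to the rescue: Multi-pass streaming lower bounds for approximate matchings. In *Proc. FOCS*, 2023.
5. G. Barnes, J. F. Buss, W. L. Ruzzo, and B. Schieber. A sublinear space, polynomial time algorithm for directed $s$-$t$ connectivity. *SIAM J. Comput.* 27, 1998.
6. G. Barnes and J. A. Edmonds. Time-space lower bounds for directed $st$-connectivity on graph automata models. *SIAM J. Comput.* 27, 1998.
7. P. Beame. A general sequential time-space tradeoff for finding unique elements. *SIAM J. Comput.* 20, 1991.
8. S. Behnezhad, M. Roghani, and A. Rubinstein. Approximating maximum matching requires almost quadratic time. In *Proc. STOC*, 2024.
9. A. Borodin and S. Cook. A time-space tradeoff for sorting on a general sequential model of computation. *SIAM J. Comput.* 11, 1982.
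10. L. Chen, G. Kol, D. Paramonov, R. R. Saxena, Z. Song, and H. Yu. Almost optimal super-constant-pass streaming lower bounds for reachability. In *Proc. STOC*, 2021.
11. S. A. Cook and C. W. Rackoff. Space lower bounds for maze threadability on restricted machines. *SIAM J. Comput.* 9, 1980.
12. A. Czumaj, P. Peng, and Y. Wang. Near-linear lower bounds for testing directed acyclicity. arXiv:2611.04901, 2026.
13. J. Edmonds, C. K. Poon, and D. Achlioptas. Tight lower bounds for $st$-connectivity on the NNJAG model. *SIAM J. Comput.* 28, 1999.
14. A. Elmasry, T. Hagerup, and F. Kammer. Space-efficient basic graph algorithms. In *Proc. STACS*, 2015.
15. T. Hagerup and F. Kammer. Succinct choice dictionaries. arXiv:1604.06058, 2016.
16. J. Kilian, E. Petrank, and G. Tardos. Probabilistically checkable proofs with zero knowledge. In *Proc. STOC*, 1997.
17. H. Klauck, R. Špalek, and R. de Wolf. Quantum and classical strong direct product theorems and optimal time-space tradeoffs. *SIAM J. Comput.* 36, 2007.
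18. E. Mossel, J. Neeman, and A. Sly. Reconstruction and estimation in the planted partition model. *Probab. Theory Relat. Fields* 162, 2015.
19. W. J. Savitch. Relationships between nondeterministic and deterministic tape complexities. *J. Comput. Syst. Sci.* 4, 1970.
20. L. G. Valiant. A scheme for fast parallel communication. *SIAM J. Comput.* 11, 1982.
21. H. Yu and W. Zhan. Randomized vs. deterministic separation in time-space tradeoffs of multi-output functions. In *Proc. ITCS*, 2024. arXiv:2306.15817.
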